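# The lifetime of a metastable phase in every dimension: the Ising model below $T_c$ and the zero-field Blume–Capel model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp exponential rate of the lifetime of the minus phase of the kinetic Ising model on $\mathbb Z^d$ in a vanishing positive field, for every $d\ge3$ and every subcritical temperature. Schonmann and Shlosman did this for $d=2$ in 1998. The same proof treats the Blume–Capel model with zero field and zero chemical potential on $\mathbb Z^d$, $d\ge2$. There nucleation is driven by entropy, and in the plane the lifetime is $\exp((\frac43+o(1))\beta^2e^{4\beta})$. The main tool is a general inequality for reversible spin dynamics: after a time below surface order, closeness in Hamming distance implies closeness in total variation.

## 1. Introduction

Kim [K] studied the Blume–Capel model with zero field and zero chemical potential on a fixed box as $\beta\to\infty$, and found that there is no critical droplet. He asked what happens on growing lattices and in infinite volume.

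On $\mathbb Z^d$ the three ground states are not equivalent. A site in the $0$ phase has two excitations of lowest energy, while a site in a $\pm1$ phase has one. This favours the $0$ phase by about $e^{-2d\beta}$ per site [BS]. Kim's question is therefore a case of the basic problem of metastability: how long does a phase survive in infinite volume when its free energy slightly exceeds that of another phase?

Classical nucleation theory predicts the answer. Critical droplets, of free energy $E$, appear at rate $e^{-E}$ per site and then grow linearly. The lifetime $t$ should thus satisfy $t^{d+1}\approx e^{E}$.

### Previous results

- Schonmann [S] proved for the Ising model at low temperature, in every dimension, that the logarithm of the lifetime has order $h^{-(d-1)}$ as $h\downarrow0$. His constants do not match.
- Schonmann and Shlosman [SS] found the sharp constant for $d=2$ and all $T<T_c$.
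- Bodineau, Graham and Wouts [BGW] proved upper bounds of Wulff type for dilute Ising models in general dimension.
- In the different regime of fixed $h$ and $T\to0$, the sharp rate is due to Dehghanpour and Schonmann [DS] for $d=2$, and to Cerf and Manzo [CM] for $d\ge3$.
- For the Blume–Capel model, infinite volume [MO] and growing tori [LLM] have been treated with a fixed nonzero field.

To our knowledge, the sharp rate was not known for $d\ge3$ at any fixed positive temperature, nor for the zero-field Blume–Capel model in any dimension.

### Models

The **Ising model** has spins $\pm1$ and weight $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x)$. We fix $d\ge3$ and $\beta>\beta_c$, and let $h\downarrow0$. Let $\mu^\pm$ be the zero-field pure phases and $m^*$ the spontaneous magnetization. Let $\tau$ be the surface tension, with the factor $\beta$ included.

The **Blume–Capel model** has spins $-1,0,1$ and weight $e^{-\beta H}$, where $H=\sum_{x\sim y}(\sigma_x-\sigma_y)^2$. We fix $d\ge2$ and let $\beta\to\infty$.

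Each model has an energy scale $b$, a length $N$, a Wulff shape $W$ and an order parameter $\psi$:

| | $b$ | $N$ | $W$ | $\psi(s)$ |
|---|---|---|---|---|
| Ising | $1$ | $1/(2m^*h)$ | $\{x: x\cdot n\le\tau(n)\ \forall n\in S^{d-1}\}$ | $(s+m^*)/(2m^*)$ |
| Blume–Capel | $\beta$ | $\beta e^{2d\beta}$ | $[-1,1]^d$ | $\mathbf 1\{s\ge0\}$ |

Put
$$a=bN^{d-1},\qquad \Gamma=(d-1)^{d-1}|W|.$$
The critical droplet is $(d-1)NW$, and its free energy is $\Gamma a$ to leading order.

The process $\sigma_t$ is any of the following reversible continuous-time single-spin dynamics:

- the heat-bath dynamics;
- any dynamics in which a spin jumps only to an adjacent value, with translation-invariant rates of fixed finite range lying in $[e^{-Cb},C]$, such that upward rates increase and downward rates decrease with the other spins.

The second class contains the Ising Metropolis dynamics. It also contains the Blume–Capel Metropolis dynamics without direct jumps between $-1$ and $+1$, as in [MO]. We write $\ominus$ for the all-minus configuration.

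### Results

**Theorem 1 (Ising).** *Let $d\ge3$, $\beta>\beta_c$ and*
$$\lambda_c=\frac{|W|}{d+1}\Big(\frac{d-1}{2m^*}\Big)^{d-1}.$$
*Start the dynamics on $\mathbb Z^d$ from $\ominus$, or from equilibrium in a fixed negative field. Let $h\downarrow0$ and $t=t(h)\to\infty$. Then the law of $\sigma_t$ converges locally*

- *to $\mu^-$ if $\limsup h^{d-1}\log t<\lambda_c$;*
- *to $\mu^+$ if $\liminf h^{d-1}\log t>\lambda_c$.*

**Theorem 2 (Blume–Capel).** *Let $d\ge2$ and $E_\beta=2^d(d-1)^{d-1}\beta^de^{2d(d-1)\beta}$. Start the dynamics on $\mathbb Z^d$ from $\ominus$. Let $\beta\to\infty$ and $t=t(\beta)$. Then*

- *$\mathbb P(\sigma_t(0)=-1)\to1$ if $\limsup(\log t)/E_\beta<1/(d+1)$;*
- *$\mathbb P(\sigma_t(0)=0)\to1$ if $\liminf(\log t)/E_\beta>1/(d+1)$.*

So in infinite volume the lifetime is governed by a critical droplet after all, namely a cube of side $2(d-1)\beta e^{2d\beta}$. In both theorems the threshold for $a^{-1}\log t$ is $\Gamma/(d+1)$, and the second assertion holds for every initial state.

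**Theorem 3 (growing tori).** *On a torus of side $L$ with $a^{-1}\log L\to\alpha\in(0,\infty]$, both theorems hold with the threshold for $a^{-1}\log t$ replaced by*
$$\lambda_*=\max\{\Gamma-d\alpha,\ \Gamma/(d+1)\}.$$

For $\mathbb Z^d$ we set $\alpha=\infty$.

**Scope.** In the plane, [SS] also allows the initial law $\mu^-$ and expands the metastable state in powers of $h$. We do not prove these refinements. Kim's Metropolis rates allow direct jumps between $-1$ and $+1$ and are not attractive, so they fall outside the class above.

**Method.** The proof in [SS] rests on precise estimates for planar contours. We use only surface-order large deviations, whose errors have size $e^{o(a)}$. Theorem 6 makes this sufficient: it shows that no bottleneck of surface order separates configurations with the same macroscopic profile.

In Section 4 we use it to move a droplet through a finite sequence of radii. We obtain the nucleation probability by shrinking a droplet and reversing time. In Section 5 we bound the nucleation rate from above. There we penalize the local droplet volume, which gives a soft version of the restricted ensembles of [S, SS].

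## 2. Setting and equilibrium estimates

### 2.1 Notation

All limits refer to $h\downarrow0$ or $\beta\to\infty$, with the other parameters ($K,\varepsilon,\theta,\dots$) fixed. Note that $b/N\to0$ and $b+\log N=o(a)$.

"Whp" means with probability tending to one. An event is *negligible* if, for every $M$, its probability is eventually at most $e^{-Ma}$. We write $\|\cdot\|$ for total variation distance, $d_H$ for Hamming distance and $\preceq$ for stochastic order. Constants $C,c$ do not depend on the limit parameter, and we write $C_K$ when dependence on $K$ matters.

Set
$$v_r=|rW|,\qquad \varphi(v)=d|W|^{1/d}v^{(d-1)/d},\qquad F(v)=\varphi(v)-v .$$
Then $\varphi(v_r)=dv_r/r$. The function $F$ is strictly concave, vanishes at $0$ and $v_d$, and attains its maximum $\Gamma$ at $v_c:=v_{d-1}$.

For bounded $D\subset\mathbb R^d$ let
$$D_N=ND\cap\mathbb Z^d,\qquad V(D)=N^{-d}\sum_{x\in D_N}\psi(\sigma_x).$$
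This increasing function measures the volume of stable phase in $D$. Let $Q_K=[-K,K]^d$, and let $\Omega_K$ be the set of configurations equal to $-1$ outside $(Q_K)_N$.

The *reference weight* is the true weight multiplied by $\exp(-\frac bN\sum_x\psi(\sigma_x))$. For Ising this is the zero-field weight. A *field* is a function $g\ge0$ on $Q_K$ taking finitely many values, each on a Jordan measurable set. Let $\mu_K^g$ be the probability on $\Omega_K$ proportional to the reference weight times
$$\exp\Big(\frac bN\sum_x g(x/N)\psi(\sigma_x)\Big).$$
Write $\mu_K=\mu^0_K$. The true model corresponds to $g\equiv1$.

The *$(K,g)$-dynamics* freezes the spins outside $(Q_K)_N$ at $-1$ and is reversible for $\mu_K^g$. In the heat-bath case it is the heat-bath dynamics for $\mu_K^g$. Otherwise we multiply the true rate of an upward jump $s\to s'$ at $x$ by $\exp\{\frac bN(g(x/N)-1)(\psi(s')-\psi(s))\}$.

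We build all dynamics from the same Poisson clocks and uniform marks, in the usual monotone way. The process is then increasing in the initial state, in $g$ and in $K$. In particular, for $g\le1$ the $(K,g)$-dynamics and its translates are lower bounds for the true dynamics.

### 2.2 Reduction

It suffices to prove, for the initial states in the theorems, that
$$\limsup a^{-1}\log t<\lambda_*\ \Longrightarrow\ \limsup\mathbb E\,\psi(\sigma_t(0))\le0,\tag{1}$$
$$\liminf a^{-1}\log t>\lambda_*\ \Longrightarrow\ \liminf\mathbb E\,\psi(\sigma_t(0))\ge1.\tag{2}$$
By monotonicity, (2) from $\ominus$ implies (2) from every initial state.

For Blume–Capel, (2) applied to the spin-flipped dynamics also excludes the value $+1$.

For Ising, compare with the dynamics in a fixed cube with frozen minus or plus exterior. This shows that every limit point of the law of $\sigma_t$ lies between $\mu^-$ and $\mu^+$. Ordered measures with equal one-site marginals coincide, so (1) and (2) identify the limit.

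### 2.3 Equilibrium estimates

**Proposition 4.** *Fix $K$.*

**(S1)** *Let $D_1,\dots,D_k$ be a partition of $Q_K$ into Jordan measurable sets, and let $B\subset\mathbb R^k$ be closed. Then*
$$\limsup \frac1a\log\mu_K\big((V(D_i))_i\in B\big)\le-\inf\Big\{\varphi\Big(\sum_i y_i\Big):y\in B,\ 0\le y_i\le|D_i|\Big\}.$$

**(S2)** *If $rW\subset\operatorname{int}Q_K$ and $\eta>0$, then $\mu_K(V(rW)\ge v_r-\eta)\ge e^{-a(\varphi(v_r)+o(1))}$.*

**(S3)** *If $\mu_K(\mathcal T)\to1$, then the event $d_H(\sigma,\mathcal T)>(V(Q_K)+1)N^d$ is negligible for $\mu_K$.*

**(S4)** *For Blume–Capel and any field $g$, under $\mu_K^g$ the number of spins $+1$ is $o(N^d)$ whp.*

**Proof for Ising.** We use the large deviation principle of Cerf and Pisztora [CP]; see also [B1]. It concerns the profile obtained by averaging $\psi(\sigma_x)$ over suitable mesoscopic blocks, of side $o(N)$.

> Under $\mu_K$, the profile satisfies a large deviation principle in $L^1(Q_K)$ with speed $N^{d-1}$. The rate is $\int_{\partial^*E}\tau(n)\,d\mathcal H^{d-1}$ at the indicator of a set $E\subset Q_K$ of finite perimeter, and $+\infty$ at all other functions.

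This is proved in [CP] below the slab threshold, at temperatures with only two extremal translation-invariant Gibbs states. Bodineau [B2, B3] proved that both conditions hold for every $\beta>\beta_c$.

By the Wulff inequality [F], the rate at $\mathbf 1_E$ is at least $\varphi(|E|)$, with equality for $E=rW$. Also $V(D)$ differs by a deterministic $o(1)$ from the integral of the profile over $D$. This gives (S1) and (S2).

For (S3), tile $(Q_K)_N$, up to $O(N^{d-1})$ sites, by cubes of fixed side $\ell$. Let $Y$ consist of independent zero-field samples with minus boundary condition in these cubes, and of $-1$ elsewhere. Choose $\ell$ so large that $\mathbb E\,V_Y(Q_K)\ge-1/8$ eventually.

Couple $Y\le\sigma$ with $\sigma\sim\mu_K$. Then
$$d_H(\sigma,Y)\le N^d\big(V_\sigma(Q_K)-V_Y(Q_K)\big).$$
Since $\mathbb E\,V_\sigma(Q_K)\le0$ and $\mu_K(\mathcal T)\to1$, we get $\mathbb E\,d_H(Y,\mathcal T)\le(\frac18+o(1))N^d$. Apply the bounded differences inequality to the independent cubes. Outside an event of probability $e^{-cN^d}$, it gives $V_Y(Q_K)\ge-1/4$ and $d_H(Y,\mathcal T)\le N^d/4$. The triangle inequality now gives (S3). ∎

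**Proof for Blume–Capel.** Let $\Lambda=(Q_K)_N$ and $z=e^{-2d\beta}=b/N$, so that $z|\Lambda|=O(a)$. The reference weight is $w(\sigma)=\exp(-\beta H(\sigma)-z\sum_x\psi(\sigma_x))$. Let $Z$ be its sum over $\Omega_K$. A configuration with $k$ zeros and no $+1$ has $H\le2dk$, so
$$Z\ge(1+ze^{-z})^{|\Lambda|}=e^{z|\Lambda|-o(a)}.\tag{3}$$

*Contours.* Call an edge broken if its two spins differ. Call two edges adjacent if they lie on a common unit square. The restriction of $\nabla\sigma$ to a connected component of broken edges is curl-free. Since $d\ge2$, it is the gradient of a finitely supported $u:\mathbb Z^d\to\mathbb Z$. We call these functions $u$ the contours of $\sigma$. They satisfy $\sigma+1=\sum u$ and $H(\sigma)=\sum H(u)$.

The edge-isoperimetric inequality in $\mathbb Z^d$ gives
$$H(u)\ge2d|\operatorname{supp}u|^{(d-1)/d}=\varphi(|\operatorname{supp}u|).\tag{4}$$
The *elementary* contours $\pm\mathbf 1_{\{x\}}$ have energy $2d$, and all others have energy at least $2d+1$. There are at most $|\Lambda|C^j$ possible contours of energy $j$.

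Erasing all elementary contours of $\sigma$ gives a configuration $\tilde\sigma\in\Omega_K$. Given $\tilde\sigma$, at most $1+\psi(\tilde\sigma_x)$ elementary contours are possible at $x$, and each multiplies the weight by at most $ze^z$. So the total weight of all $\sigma$ with a given $\tilde\sigma$ is at most
$$w(\tilde\sigma)\exp\Big(ze^z\sum_{x\in\Lambda}(1+\psi(\tilde\sigma_x))\Big)\le e^{-\beta H(\tilde\sigma)+z|\Lambda|+o(a)}.$$

Fix $\gamma\in(0,1)$ and put $M=(2d+1)/\gamma$. Call a contour large if its energy exceeds $M$, and let $H_{\rm lg}$ be the total energy of the large contours. Summing over all sets of non-elementary contours,
$$\sum_\sigma w(\sigma)e^{(1-\gamma)\beta H_{\rm lg}(\sigma)}\le e^{z|\Lambda|+o(a)}\exp\Big(|\Lambda|\sum_{j>2d}(Ce^{-\beta})^j+|\Lambda|\sum_{j>M}(Ce^{-\gamma\beta})^j\Big)=e^{z|\Lambda|+o(a)}.\tag{5}$$
In particular $Z=e^{z|\Lambda|+o(a)}$.

*(S1).* The event $H\ge\gamma N^d/M$ has probability at most $3^{|\Lambda|}e^{-\beta\gamma N^d/M}$, so it is negligible. By (4), a contour that is not large has $|\operatorname{supp}u|\le MH(u)$. Outside this event, such contours therefore cover at most $\gamma N^d$ sites.

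Then $V(Q_K)\ge v>\gamma$ forces $H_{\rm lg}\ge\varphi(v-\gamma)N^{d-1}$, by (4) and subadditivity of $\varphi$. Apply Markov's inequality with (3) and (5), and let $\gamma\downarrow0$:
$$\mu_K(V(Q_K)\ge v)\le e^{-a(\varphi(v)-o(1))}.$$
This implies (S1), because $0\le V(D_i)\le|D_i|+o(1)$ always.

*(S2).* Let $D=(rW)_N$, and let $\nu$ be the following product measure. On $D$ the spin is $\pm1$ with probability $z$ each, and $0$ otherwise. On $\Lambda\setminus D$ it is $0$ with probability $z$, and $-1$ otherwise.

The entropy of $\nu$ is $(|\Lambda|+|D|)(2d\beta z+z+O(z^2))$. Writing each $\nu[(\sigma_x-\sigma_y)^2]$ as two variances plus a squared difference of means, we get
$$\beta\nu(H)\le2d\beta z(|\Lambda|+|D|)+a\varphi(v_r)+o(a).$$
Also $z\,\nu(\sum_x\psi(\sigma_x))=z|D|+o(a)$. Hence the relative entropy satisfies $\operatorname{Ent}(\nu|\mu_K)\le a\varphi(v_r)+o(a)$.

The event $B=\{V(rW)\ge v_r-\eta\}$ has $\nu(B)\to1$. The entropy inequality $\log\mu_K(B)\ge-(\operatorname{Ent}(\nu|\mu_K)+\log2)/\nu(B)$ gives (S2).

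*(S3).* We have $d_H(\sigma,\ominus)=N^dV(Q_K)$. By (S1), $\mathcal T$ eventually contains a configuration with $V(Q_K)\le1$.

*(S4).* Condition on the set $\{x:\sigma_x\ge0\}$. The spins on it form a $\{0,1\}$-valued Ising model with cost $\beta$ per disagreeing edge. A spin $1$ pays a further $3\beta$ for each neighbour outside the set. This model is dominated by the $0$ phase of the zero-field $\{0,1\}$ model on $\mathbb Z^d$, whose density of ones tends to zero by the Peierls estimate. ∎

**Lemma 5.** *Fix $K$ and $\eta>0$. Rectangles are axis-parallel and contained in $Q_K$.*

*(a) Under $\mu_K$, the event that $V(D)<-\eta$ for some rectangle $D$ is negligible. The event that $|V(D)|>\eta$ for some rectangle has probability at most $e^{-ca}$. Moreover $\mu_K(e^{a\varphi(V(D)_+)})\le e^{o(a)}$, uniformly over rectangles.*

*(b) Let a field $g$ equal $g_i$ on the sets $D_i$ of a partition. On $\prod_i[0,|D_i|]$ put $\Phi(y)=\varphi(\sum y_i)-\sum g_iy_i$. Suppose that $(|D_i\cap\rho W|)_i$ minimizes $\Phi$ for some $\rho\ge0$ with $\rho W\subset\operatorname{int}Q_K$. Then*
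$$\mu_K\big(e^{a\sum g_iV(D_i)}\big)=e^{-a(\min\Phi+o(1))},$$
*and under $\mu_K^g$ the vector $(V(D_i))_i$ is whp within $o(1)$ of the set of minimizers.*

**Proof.** (a) Since $\psi$ is bounded, finitely many rectangles approximate all others with an arbitrarily small error in $V$. Apply (S1) to each partition $\{D,Q_K\setminus D\}$, and use Varadhan's upper bound for the last claim.

(b) By (S1) and Varadhan's upper bound, a closed set $B$ contributes at most $e^{-a(\inf_B\Phi-o(1))}$ to the expectation. By (S1) again, outside a negligible event $V(\rho W)\ge v_\rho-\eta$ implies $V(D_i)\ge|D_i\cap\rho W|-2\eta$ for all $i$. So (S2), with $\eta\downarrow0$, gives the matching lower bound. Both claims follow. ∎

## 3. From Hamming distance to total variation

In this section $\mu=\mu_K^g$, and $P_t$ is the semigroup of the $(K,g)$-dynamics. The proof of the next theorem uses neither monotonicity nor Proposition 4.

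**Theorem 6.** *For every $K$ and $\varepsilon>0$ there is $\theta>0$ such that the following holds for every field $g$. Uniformly over $t\ge e^{\varepsilon a}$, initial laws $\nu,\nu'$, and couplings $(X,X')$ of $\nu P_t$ and $\nu'P_t$,*
$$\|\nu P_t-\nu'P_t\|^2\le\mathbb P\big(d_H(X,X')>\theta N^d\big)+o(1).$$

Let $\sigma^{x,s}$ be $\sigma$ with the spin at $x$ set to $s$, and put
$$\mathcal D(f)=\sum_{x\in(Q_K)_N}\sum_s\mu\big[(f(\sigma^{x,s})-f(\sigma))^2\big].$$
Changing one spin changes $\mu$ by a factor at most $e^{Cb}$. Since $g/N\to0$, this eventually holds with $C$ independent of $g$.

The key step is a pointwise inequality, in the form used by Hajłasz [H] to define gradients on metric spaces.

**Lemma 7.** *For every $K$ and $\varepsilon>0$ there is $\theta>0$ such that, for every field $g$, eventually the following holds. For each $f:\Omega_K\to\mathbb R$ there is $G\ge0$ with $\mu(G^2)\le e^{\varepsilon a}\mathcal D(f)$ and*
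$$|f(\sigma)-f(\sigma')|\le G(\sigma)+G(\sigma')\quad\text{whenever } d_H(\sigma,\sigma')\le\theta N^d.$$

**Proof.** Let $\delta\in(0,1)$ and $\ell=\lfloor\delta N\rfloor$. For $0\le j<\ell$ define the grid
$$\mathbb G_j=\{x\in(Q_K)_N:\ x_i\equiv j \pmod\ell\text{ for some }i\}.$$
It has at most $C_KN^{d-1}/\delta$ sites, and each site lies in at most $d$ grids. Let $f_j$ be the conditional expectation of $f$ under $\mu$ given the spins on $\mathbb G_j$.

Given these spins, the boxes forming the complement of the grid are independent. In each box the Poincaré constant for $\mathcal D$ is at most $\ell^de^{Cb\ell^{d-1}}$. This is the canonical path bound of [S]: change one configuration into another in lexicographic order, and note that exchanging initial segments of two configurations changes the product of their weights by a factor at most $e^{Cb\ell^{d-1}}$. By tensorization, with norms in $L^2(\mu)$,
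$$\|f-f_j\|_2^2\le e^{C\delta^{d-1}a}\,\mathcal D(f).\tag{6}$$

Put $k=\lceil d\theta N^d/\ell\rceil$. A *modification* $M$ sets at most $k$ specified spins of $\mathbb G_j$ to specified values. There are at most $(C_K/\theta)^k$ modifications. For any function $u$ we have $\|u\circ M\|_2\le e^{Cbk}\|u\|_2$. Changing the spins one at a time therefore gives $\|f\circ M-f\|_2^2\le e^{Cbk}\mathcal D(f)$. Together with (6) and the triangle inequality,
$$\|f_j\circ M-f_j\|_2^2\le e^{Cbk+C\delta^{d-1}a}\,\mathcal D(f).$$

Define
$$G=\max_j\Big(|f-f_j|+\max_M|f_j\circ M-f_j|\Big).$$
Bounding the maxima of squares by sums,
$$\mu(G^2)\le\exp\Big\{a\Big(C\delta^{d-1}+C\frac\theta\delta\log\frac{C_K}\theta+o(1)\Big)\Big\}\mathcal D(f).$$
Choose $\delta$, and then $\theta$, so that the exponent is at most $\varepsilon a$.

If $d_H(\sigma,\sigma')\le\theta N^d$, then some grid $\mathbb G_j$ contains at most $k$ disagreements. For this $j$ there is $M$ with $f_j(M\sigma)=f_j(\sigma')$, and the inequality follows. ∎

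**Proof of Theorem 6.** Let $f,f'$ be the densities of $\nu P_t,\nu'P_t$ with respect to $\mu$, and let $\mathcal L$ be the generator.

The total jump rate is at most $R=C_KN^d$, so $P_t$ is a Poisson$(Rt)$ mixture of powers of one Markov kernel. Differentiating the Poisson weights in $t$ gives $\mu(|\mathcal Lf|)\le\sqrt{R/t}$.

All transition probabilities at time $1$, and all values $\mu(\sigma)$, are at least $e^{-C_K(b+\log N)N^d}$. Hence $|\log f|\le a^3$ eventually.

Jumps to adjacent values have rate at least $e^{-Cb}$, and $(p-q)(\log p-\log q)\ge4(\sqrt p-\sqrt q)^2$. Therefore
$$\mathcal D(\sqrt f)\le-e^{Cb}\mu(\log f\cdot\mathcal Lf)\le e^{-\varepsilon a/2+o(a)}.$$
The same holds for $f'$.

Apply Lemma 7 with $\varepsilon/4$ to both coordinates of $u=(\sqrt f,\sqrt{f'})$. We obtain $G$ with $\mu(G^2)=o(1)$ such that $|u(X)-u(X')|\le G(X)+G(X')$ whenever $d_H(X,X')\le\theta N^d$.

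Let $\chi=f/(f+f')=(u_1/|u|)^2$. On the same event,
$$|\chi(X)-\chi(X')|\le\frac{4|u(X)-u(X')|}{\max(|u(X)|,|u(X')|)}\le\frac{4G(X)}{\sqrt{f(X)}}+\frac{4G(X')}{\sqrt{f'(X')}}.$$
The right side has expectation at most $8\mu(G^2)^{1/2}=o(1)$. On the other hand, by Cauchy–Schwarz,
$$\mathbb E[\chi(X)-\chi(X')]=\mu\big[(f-f')(\chi-\tfrac12)\big]=\mu\Big[\frac{(f-f')^2}{2(f+f')}\Big]\ge\|\nu P_t-\nu'P_t\|^2 .$$
Since $0\le\chi\le1$, the theorem follows. ∎

For $r\ge0$ with $rW\subset Q_K$, let
$$\mathcal C(r,\theta)=\{V(rW)\ge v_r-\theta,\ \ V(Q_K\setminus rW)\le\theta\}.$$
For Blume–Capel we also require that at most $\theta N^d$ spins equal $+1$.

**Corollary 8.** *For every $K$ and $\varepsilon>0$ there is $\theta=\theta(K,\varepsilon)>0$ such that, for every $g$ and $r$, uniformly over $t\ge e^{\varepsilon a}$ and $\nu,\nu'$,*
$$\|\nu P_t-\nu'P_t\|^2\le\nu P_t(\mathcal C(r,\theta)^c)+\nu'P_t(\mathcal C(r,\theta)^c)+o(1).$$

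**Proof.** Run both processes with the same clocks, and let $X,X'$ be their states at time $t$. By Theorem 6 it suffices to show that, outside an event of probability $o(1)$, $X,X'\in\mathcal C(r,\theta)$ implies $d_H(X,X')\le7\theta N^d$.

For Blume–Capel, every element of $\mathcal C(r,\theta)$ is within distance $(3\theta+o(1))N^d$ of the configuration equal to $0$ on $(rW)_N$ and $-1$ elsewhere.

For Ising, $X$ and $X'$ lie between the states $X^-\le X^+$ reached from the two extreme configurations. Compare $X^\pm$ with the independent dynamics in disjoint cubes of fixed side $\ell$, each with frozen exterior $\pm$. As $t\to\infty$ and the fields vanish, the law in each cube tends to the zero-field Gibbs measure with that boundary condition. The law of large numbers, followed by $\ell\to\infty$, gives whp
$$V_{X^+}(rW)\le v_r+o(1),\qquad V_{X^-}(Q_K\setminus rW)\ge-o(1).$$
So if $X\in\mathcal C(r,\theta)$, then $X$ differs from $X^+$ on at most $(\theta+o(1))N^d$ sites of $(rW)_N$. It differs from $X^-$ on at most as many of the other sites. The same holds for $X'$. ∎

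## 4. Nucleation and growth: proof of (2)

Let $r_*=d+1$, and fix $K$ with $(r_*+1)W\subset\operatorname{int}Q_K$. Fix $\varepsilon>0$ and put $T=e^{\varepsilon a}$. Let $\theta$ be valid in Corollary 8 for both $K$ and $K+1$.

The finite-box processes below are started from $\ominus$ or from some $\mu_K^g$, and use finitely many fields. Their laws are thus dominated by $\mu_{K+1}^g$ for a large constant $g$. By (S4), the condition on spins $+1$ in $\mathcal C$ holds whp for all of them, and we do not mention it again.

Call a law $\nu$ on $\Omega_K$ *$\rho$-prepared* if $V(\rho W)\to v_\rho$ in probability and $\nu$ is within total variation $o(1)$ of a measure
$$\tilde\nu\le e^{a(\varphi(v_\rho)+o(1))}\mu_K.$$

If $c\rho>d$, then $\varphi(y_1+y_2)-cy_1$, with $y_1\in[0,v_\rho]$ and $y_2\ge0$, has the unique minimizer $(v_\rho,0)$. Lemma 5(b) then shows that
$$\mu_K^{c\mathbf 1_{\rho W}}\text{ is $\rho$-prepared, and under it } V(Q_K)\to v_\rho\text{ in probability}.\tag{7}$$
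In particular $\pi:=\mu_K^{\mathbf 1_{r_*W}}$ is $r_*$-prepared.

### 4.1 Reaching a slightly supercritical droplet

**Lemma 9.** *There are $r\in(d-1,d)$, an $r$-prepared Gibbs measure $\hat\mu$ and a constant $n$ with the following property. If $\hat\mu(B)\to1$, then the $(K,\mathbf 1_{rW})$-dynamics started from $\ominus$ is in $B$ at time $2nT$ with probability at least $(1-o(1))e^{-\Gamma a}$.*

**Proof.** Choose $r\in(d-1,d)$ so close to $d-1$ that
$$v\le v_r\text{ and }F(v)\ge F(v_r)\quad\Longrightarrow\quad v\ge v_r-\theta/4.$$
Choose $0=s_0<\dots<s_n=r$ with $v_{s_j}-v_{s_{j-1}}\le\theta/4$, and then $A\ge1$ with $Av_{s_1}>\Gamma$. Set
$$g_0=\mathbf 1_{rW},\qquad g_j=\mathbf 1_{rW}+A\mathbf 1_{s_jW}\quad(j\ge1),\qquad \nu_j=\mu_K^{g_j}.$$
By (7), $\hat\mu:=\nu_n$ is $r$-prepared.

We claim that under $\nu_j$, whp,
$$V(s_jW)\ge v_{s_j}-o(1),\qquad V(Q_K)\le v_{s_j}+\theta/4+o(1).\tag{8}$$
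Apply Lemma 5(b). A minimizer has no volume outside $rW$ and fills $s_jW$ first. So its total volume $v$ minimizes $F(v)-A\min(v,v_{s_j})$ on $[0,v_r]$.

For $j=0$ the only minimizer is $0$, because $r<d$. For $j\ge1$, piecewise strict concavity and the choice of $A$ leave only $v_{s_j}$ and $v_r$. The second can be a minimizer only if $F(v_{s_j})\ge F(v_r)$, and then $v_r\le v_{s_j}+\theta/4$. This proves (8).

*Shrinking.* Run the $g_{j-1}$-dynamics for time $T$ from $\nu_j$. The resulting law lies between $\nu_{j-1}$ and $\nu_j$. By (8), both it and $\nu_{j-1}$ are concentrated on $\mathcal C(s_{j-1},\theta)$. By Corollary 8 their distance is $o(1)$. Hence using the fields $g_{n-1},\dots,g_0$ in turn, each for time $T$, takes $\hat\mu$ to within $o(1)$ of $\nu_0$.

Let $P$ be the kernel of the $g_0$-dynamics at time $nT$. Since $g_0\le g_j$, both $\hat\mu P$ and $\delta_\ominus P$ are dominated by the law just constructed. So both are concentrated on $\mathcal C(0,\theta)$, and Corollary 8 gives
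$$\|\hat\mu P-\nu_0\|\to0,\qquad\|\delta_\ominus P-\nu_0\|\to0.\tag{9}$$

*Time reversal.* By Lemma 5(b),
$$f:=\frac{d\hat\mu}{d\nu_0}=\exp\{a(AV(rW)-Av_r+F(v_r)+o(1))\}.$$
Since $F(v_r)<\Gamma$, the set $B'=B\cap\{f\le e^{\Gamma a}\}$ has $\hat\mu(B')\to1$. With $q=d(\delta_\ominus P)/d\nu_0$,
$$\delta_\ominus P^2(B)=\nu_0(q\,P\mathbf 1_B)\ge e^{-\Gamma a}\,\nu_0\big(q\,P(f\mathbf 1_{B'})\big).$$
By reversibility and (9), the nonnegative functions $q$ and $P(f\mathbf 1_{B'})$ both tend to $1$ in $L^1(\nu_0)$. So the last expectation is at least $1-o(1)$. ∎

### 4.2 Growing to radius $r_*$

**Lemma 10.** *A finite sequence of $(K,g)$-dynamics with $g\le1$, of total duration $O(T)$, takes $\hat\mu$ to within $o(1)$ of $\pi$.*

**Proof.** Put $\varepsilon'=\min\{\varepsilon,(\Gamma-F(v_r))/2\}$, $T'=e^{\varepsilon'a}$ and $\theta'=\theta(K,\varepsilon')$.

Let $r\le\rho\le\rho'\le r_*$, and let $\nu$ be $\rho$-prepared. Let $P_t$ be the semigroup for the field $\mathbf 1_{\rho'W}$. Write $V'=V(\rho'W)$ and $V''=V(Q_K\setminus\rho'W)$.

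Events negligible for $\mu_K$ have $\tilde\nu$-measure $o(1)$. By (S1), after discarding mass $o(1)$ we may assume that $V'\ge v_\rho-o(1)$ on the support of $\tilde\nu$. Then
$$\tilde\nu P_t\le e^{a(F(v_\rho)+o(1))}\,e^{aV'}\mu_K\tag{10}$$
at $t=0$. The right side is an invariant measure, so (10) holds for all $t$.

A jump changes $V'$ by $O(N^{-d})$. By (10) and (S1), the set $\{|V'-v_c|\le CN^{-d}\}$ has mass at most $e^{-a(\Gamma-F(v_\rho)-o(1))}\le e^{-a(2\varepsilon'-o(1))}$ at every time. The expected number of jumps from this set before time $T'$ therefore tends to zero. So whp $V'$ stays above $v_c$ until $T'$.

Use (10) and (S1) once more. At time $T'$, whp $(V',V'')$ is within $o(1)$ of the set
$$\{v_c\le y_1\le v_{\rho'},\quad y_2\ge0,\quad\varphi(y_1+y_2)-y_1\le F(v_\rho)\}.$$
Since $F$ strictly decreases on $[v_c,\infty)$, on this set
$$v_\rho\le y_1\le v_{\rho'},\qquad\varphi(v_\rho+y_2)\le\varphi(v_\rho)+v_{\rho'}-v_\rho.$$
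We conclude:

1. There is a constant $\delta>0$ such that $\nu P_{T'}$ is concentrated on $\mathcal C(\rho',\theta')$ whenever $\rho'-\rho\le\delta$.
2. If $\rho'=\rho$, then $\nu P_{T'}$ is again $\rho$-prepared, by (10).

Now suppose $\rho'-\rho\le\delta$, and let $\nu'=\mu_K^{2\cdot\mathbf 1_{\rho'W}}$, which is $\rho'$-prepared by (7). By item 1 and Corollary 8, $\|\nu P_{T'}-\nu'P_{T'}\|\to0$. By item 2, $\nu'P_{T'}$ is $\rho'$-prepared, and hence so is $\nu P_{T'}$.

Iterate from $r$ to $r_*$ in finitely many steps. In the last step take $\nu'=\pi$, which is invariant. ∎

### 4.3 Seeds

Choose $\xi\in(0,1]$ with $v_{r_*+\xi}-v_{r_*}\le\theta/2$. Let $\pi'$ be the invariant law of the $(K+1,\mathbf 1_{(r_*+\xi)W})$-dynamics, and let $P'$ be its kernel at time $T$.

We have $\pi\preceq\pi P'\preceq\pi'$. By (7), both $\pi P'$ and $\pi'$ are concentrated on $\mathcal C(r_*,\theta)$, defined in the box $Q_{K+1}$. By Markov's inequality, so is $\delta_\sigma P'$ for all $\sigma$ in a set of $\pi$-probability $1-o(1)$. Corollary 8 therefore gives a set $\mathcal S\subset\Omega_K$ with
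$$\pi(\mathcal S)\to1,\qquad\sup_{\sigma\in\mathcal S}\|\delta_\sigma P'-\pi'\|\to0,\qquad\inf_{\mathcal S}V(r_*W)\ge v_{r_*}-o(1).\tag{11}$$

Fix $\kappa\in(0,1]$ with $Q_\kappa\subset\xi W$, and put $\ell=\lfloor\kappa N\rfloor$. Say that a configuration has a *seed* at $i\in\mathbb Z^d$ if it dominates the translate by $\ell i$ of an element of $\mathcal S$.

**Creation.** Let $B$ be the set of states from which the procedure of Lemma 10 ends in $\mathcal S$ with probability at least $1/2$. Then $\hat\mu(B)\to1$, and Lemma 9 applies. Hence there is a fixed integer multiple $T_1$ of $T$ with the following property. For each $i$ and each time window of length $T_1$, some event of probability at least $\frac14e^{-\Gamma a}$ guarantees a seed at $i$ in the true process at the end of the window. This event depends only on the clocks and marks in that window and in the box $\ell i+(Q_K)_N$.

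**Propagation.** By convexity of $W$, the law $\pi'$ dominates the translates of $\pi$ by $\ell e$ for $|e|_1\le1$. So under $\pi'$ there are whp seeds at all such $e$.

Suppose the true process has a seed at $i$ at time $kT$. Choose a witness in $\mathcal S$ by a fixed rule, and run from it the translate of the dynamics $P'$, with the same clocks. Call $(i,k)$ *closed* if the outcome lacks a seed at $i$ or at some neighbour of $i$. In every other case, including when there is no seed at $i$, call $(i,k)$ *open*.

Given the past up to time $kT$, each $(i,k)$ is closed with probability at most $\eta=o(1)$, by (11). These events are conditionally independent when the corresponding boxes are disjoint. Hence, for some constant $c>0$,
$$\mathbb P(\text{$n$ given sites are all closed})\le\eta^{cn}.\tag{12}$$

The next lemma is a version of the contour argument for oriented percolation [D].

**Lemma 11.** *Suppose there is a seed at $i$ at time $0$. Let $M=|i|_1\ge1$ and $100M\le k\le2^M$. Then there is a seed at the origin at time $kT$ with probability $1-o(1)$, uniformly.*

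**Proof.** Take a shortest lattice path $i=i_0,\dots,i_M=0$. Represent $(i_j,l)$ by the unit square $(j,l)$ of the rectangle $\{0,\dots,M\}\times\{0,\dots,k\}$, with time pointing north. Let $\mathcal A$ be the smallest set that contains $(0,0)$ and that, with each open square $(j,l)$, contains the squares $(j',l+1)$ of the rectangle with $|j'-j|\le1$. Every square of $\mathcal A$ carries a seed.

Suppose $(M,k)\notin\mathcal A$. Orient the edges separating $\mathcal A$ from the rest of the rectangle so that $\mathcal A$ is on their right. They form a flow that is conserved at interior vertices, with net source one on the left and top sides together. So they contain a self-avoiding path from the left or top side to the bottom or right side.

Let this path have $n$ steps, of which $n_E$ go east and $n_W$ go west. Let $q$ be the number of steps with a closed square on their right.

- Every east step has a closed square on its right, so $n_E\le q$.
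- A north step with an open square on its right is last or is followed by a west step. A south step with an open square on its right is first or is preceded by a west step. So there are at most $q+2n_W+2$ vertical steps.
- We have $n_W\le n_E$ unless the path goes from top to bottom. In that case $n_W\le n_E+M\le n_E+n/100$.

Thus $n\le5q+3n/100+2$. A path that does not go from top to bottom has an east step, so $q\ge1$ for it. In all cases $q\ge n/10$, and the path borders at least $n/40$ closed squares.

A path with $n<M$ starts within distance $n$ of the bottom left or top right corner. A longer path has at most $k+M\le4^n$ possible starting points. Sum over starting points, paths and subsets of steps. By (12), the failure probability is at most $\sum_{n\ge1}(4\cdot3\cdot2)^n\eta^{cn/40}=o(1)$. ∎

### 4.4 Proof of (2)

Choose $\lambda$ with $\lambda_*<\lambda<\liminf a^{-1}\log t$. Then $\lambda+d\min(\alpha,\lambda)>\Gamma$. Choose $\alpha'\in(0,\min(\alpha,\lambda))$ and $\varepsilon>0$ such that
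$$\lambda+d\alpha'-\varepsilon>\Gamma,\qquad\lambda-\varepsilon>\alpha'.$$
Let $k_0=\lfloor e^{\lambda a}/T\rfloor$.

Consider the positions $i$ with $e^{\alpha'a}\le|i|_1\le2e^{\alpha'a}$, and the consecutive windows of length $T_1$ in $[0,k_0T/2]$. On a torus the boxes involved do not wrap around, because $\alpha'<\alpha$. There are at least $ce^{(d\alpha'+\lambda-\varepsilon)a}$ independent creation attempts, so whp one succeeds.

Apply the Markov property at the end of the first successful window. The remaining number of steps lies in $[k_0/2,k_0]$, so Lemma 11 applies. Thus whp there is a seed at the origin at time $k_0T$.

By (11) and translation invariance, $\mathbb E\,\psi(\sigma_{k_0T}(0))\ge1-o(1)$. The law of the process started from $\ominus$ increases with time, so (2) follows. ∎

## 5. Survival of the metastable phase: proof of (1)

We first work on the torus. For $K\ge1$ and $A>0$ define
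$$\Lambda_x=x+(Q_K)_N,\qquad V_x=N^{-d}\sum_{y\in\Lambda_x}\psi(\sigma_y),\qquad U=AaN^{-d}\sum_x(V_x-v_c)_+.$$
Let $\nu$ be the probability proportional to $e^{-U}$ times the true Gibbs weight. It is translation invariant.

**Proposition 12.** *For every $\gamma>0$ there is $\zeta>0$ such that, for every large $K$, there is $A$ for which eventually*
$$\nu(V_0\ge v_c-\zeta)\le e^{-(\Gamma-\gamma)a}.$$

The proof cuts along a surface with few defects, as in the minimal section argument of Wulff theory [B1, CP].

**Proof.** Choose a small $\zeta\in(0,1)$ such that $v_c>2\zeta$, $F(v_c+\zeta)>0$ and
$$\Gamma_\zeta:=\frac{v_c-2\zeta}{v_c+\zeta}F(v_c+\zeta)>\Gamma-\frac\gamma2+(2^{d+2}+1)\zeta .$$
We then choose $K$ as in Step 2, $A$ as in Step 1, and finally a small $\eta\in(0,\zeta)$.

Let $\Delta=(Q_{4K})_N$. Given the spins outside $\Delta$, the law $\nu$ is proportional to $e^{-U+R}\mu_{4K}$. Here $R$ accounts for the field and the boundary condition, and $|R|\le C_Ka$. As the spins in $\Delta$ vary, $U$ varies by at most $C_KAa$. So events on $\Delta$ that are negligible for $\mu_{4K}$ are negligible for $\nu$.

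Call $\sigma$ *regular* if $V(D)\ge-\eta$ for all rectangles $D\subset Q_{4K}$. By Lemma 5(a), irregularity is negligible. Call a configuration *flat* in a box if $|V|\le\eta$ on all its subrectangles.

Suppose $\sigma$ is regular, and $\sigma'$ is obtained from it by inserting flat configurations in at most $2^d$ disjoint boxes of $\Delta$. Each $V_x$ then increases by at most $2^{d+1}\eta$, and only $C_KN^d$ of them change. Hence
$$U(\sigma')\le U(\sigma)+C_KA\eta a.\tag{13}$$

**Step 1: the penalty enforces $V_x\le v_c+\zeta$.** Let $\sigma$ be regular with $V_0\ge v_c+\zeta$. Let $\sigma'$ be flat in $\Delta$ and equal to $\sigma$ elsewhere. For $x$ within a small multiple of $N$ from the origin, $V_x(\sigma)\ge v_c+\zeta/2$ and $V_x(\sigma')\le\eta$. Bounding the other terms as in (13),
$$U(\sigma)-U(\sigma')\ge Aa(c-C_K\eta)\ge cAa/2,$$
where $c=c(K,\zeta)>0$ and $\eta$ is small.

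Since $\mu_{4K}(\text{flat})\to1$, we obtain
$$\nu(V_0\ge v_c+\zeta,\ \text{regular})\le e^{C_Ka-cAa/2}.$$
Fix $A$ so that this is at most $e^{-2\Gamma a}$. By translation invariance and a union bound, outside an event of probability $e^{-\Gamma a}$,
$$\sigma\text{ is regular and }V_x\le v_c+\zeta\text{ for all }x\in\Delta.\tag{14}$$

**Step 2: finding a good grid.** Let $\mu_x^\xi$ be the reference Gibbs measure in $\Lambda_x$ with boundary condition $\xi$. Let $\mathcal T$ be the set of $\xi\in\Omega_{4K}$ such that, for all $|x|_\infty\le2KN$,
$$\mu_x^\xi(\text{flat})\ge\tfrac12,\qquad\mu_x^\xi\big(e^{a\varphi((V_x)_+)}\big)\le e^{\zeta a}.$$
By Lemma 5(a), Markov's inequality and a union bound, $\mu_{4K}(\mathcal T)\to1$.

Under (14) we have $V(Q_{4K})\le4^d(v_c+1)+o(1)$. By (S3), outside a further negligible event, $\sigma$ differs in $\Delta$ from some $\xi\in\mathcal T$ on at most $CN^d$ sites. Crucially, $C$ does not depend on $K$.

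Consider the grids $\mathbb G_j$ of Lemma 7, now in $\Delta$ and with mesh $\ell=2\lfloor KN\rfloor+2$. At most $2^d$ cells of $\mathbb G_j$ meet $\Lambda_0$. They are boxes $\Lambda_x$ with $|x|_\infty\le2KN$; let $I_j$ be the set of their centres.

For some $j$, the configurations $\sigma$ and $\xi$ differ on at most $CN^{d-1}/K$ sites of $\mathbb G_j$. For $x\in I_j$, the density of $\mu_x^\sigma$ with respect to $\mu_x^\xi$ then lies between $e^{-Ca/K}$ and $e^{Ca/K}$. If $K\ge2C/\zeta$, it follows that
$$\mu_x^\sigma(\text{flat})\ge e^{-\zeta a},\qquad\mu_x^\sigma\big(e^{a\varphi((V_x)_+)}\big)\le e^{2\zeta a}\qquad(x\in I_j).\tag{15}$$
Condition (15) depends only on the spins of $\mathbb G_j$.

**Step 3: resampling the cells.** Let $E_j$ be the event that (14), (15) and $V_0\ge v_c-\zeta$ all hold. Sums below run over $x\in I_j$.

The cells cover $\Lambda_0$ up to $O(N^{d-1})$ sites. So on $E_j$, regularity gives $\sum V_x\ge v_c-2\zeta$ when $\eta$ is small. Put $y_x=(V_x)_+\le v_c+\zeta$. By concavity, $F(y_x)\ge y_xF(v_c+\zeta)/(v_c+\zeta)$. Therefore, on $E_j$,
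$$\sum V_x\le\sum y_x\le\sum\varphi(y_x)-\Gamma_\zeta.\tag{16}$$

Condition on the spins outside these cells, and suppose that (15) holds. The conditional law is proportional to $e^{a\sum V_x-U}\bar\mu$, where $\bar\mu=\bigotimes_{x\in I_j}\mu_x^\sigma$. Compare $E_j$ with the event that all these cells are flat. Choose $\eta$ so that the error in (13) is at most $\zeta a$. By (15) and (16), the conditional probability of $E_j$ is at most
$$e^{\zeta a}\,\frac{\bar\mu(e^{a\sum V_x};E_j)}{\bar\mu(e^{a\sum V_x};\text{all flat})}\le e^{\zeta a}\,\frac{e^{-\Gamma_\zeta a+2^{d+1}\zeta a}}{e^{-2^{d+1}\zeta a}}\le e^{-(\Gamma-\gamma/2)a}.$$
Sum over the $O(N)$ values of $j$, and add the exceptional events of Steps 1 and 2. ∎

**Proof of (1).** Choose $\lambda\in(0,\lambda_*)$ with $t\le e^{\lambda a}$ eventually. Choose $\gamma>0$ with $\lambda+d\min(\alpha,\lambda)<\Gamma-\gamma$. Take $\zeta,K,A$ from Proposition 12.

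Modify the true dynamics by carrying out each jump $\sigma\to\sigma'$ only with probability $\min(1,e^{U(\sigma)-U(\sigma')})$. The modified dynamics is reversible for $\nu$. Let $Y$ be its stationary version, and let $X$ be the true process started from $Y_0$ with the same clocks.

A jump at $y$ can be refused only if $V_x\ge v_c-\zeta$ for some $x$ with $y\in\Lambda_x$. Let $R=Ce^{\lambda a}$ with $C$ large. The expected number of refusals within distance $R$ of the origin before time $t$ is at most
$$C_KN^d\,t\,\min(R,L)^d\,e^{-(\Gamma-\gamma)a}\to0.$$

Disagreements between $X$ and $Y$ originate at refusals. They spread only along chronological chains of clock rings with steps of bounded length. A chain of $n$ rings ends at the origin by time $t$ with probability at most $(C't)^n/n!$. So, for large $C$, whp no chain reaches the origin from distance $R$. Hence $X_t(0)=Y_t(0)$ whp.

The initial law of $\sigma$ is dominated by $\nu$. This is clear for $\ominus$. For the Ising measure in a fixed negative field, note that one spin flip changes $U$ by $O(1/N)$. So the density of $\nu$ with respect to that measure is eventually increasing, and the FKG inequality applies.

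By monotonicity, translation invariance and Proposition 12,
$$\mathbb E\,\psi(\sigma_t(0))\le\nu(\psi(\sigma_0))+o(1)=\frac{\nu(V_0)}{(2K)^d}+o(1)\le\frac{v_c}{(2K)^d}+o(1).$$
Since $K$ is arbitrarily large, (1) holds on tori. For $\mathbb Z^d$, take $\alpha=\infty$, with $L$ so large that the torus and infinite-volume expectations at time $t$ differ by $o(1)$. ∎

By Section 2.2, Theorems 1, 2 and 3 are proved.
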